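\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,framed,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\arabic*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\pos}{\operatorname{pos}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\hi}{\operatorname{hi}}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\Down}{\operatorname{Down}}
\newcommand{\Up}{\operatorname{Up}}
\newcommand{\ins}{\operatorname{ins}}
\newcommand{\del}{\operatorname{del}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
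\newcommand{\add}{\mathsf{add}}
\newcommand{\cross}{\mathsf{cross}}
\newcommand{\reach}{\mathsf{reach}}

\title{Discrete Fr\'echet Distance Under Translation in Near-Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes the discrete Fr\'echet distance under translation of two $n$-vertex curves in the plane in $\widetilde O(n^4)$ time. This matches the $n^{4-o(1)}$ lower bound under the Strong Exponential Time Hypothesis, and improves the previous bound of $\widetilde O(n^{14/3})$ [Bringmann, K\"unnemann and Nusser 2019]. The algorithm rests on a reachability data structure for upward plane digraphs. It takes polylogarithmic worst case time per operation when every edge announces its deletion time. For the $n\times n$ directed grid, the previous bound was $\widetilde O(n^{2/3})$ per update, even offline.

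We carry the batch repair strategy for dynamic edge connectivity [Jin and Sun 2021] over to directed reachability. The main technical ingredient is a short reachability label that can be repaired after a batch of edge insertions, at a cost proportional to the batch and without getting longer.
\end{abstract}

\tableofcontents

\section{Introduction}

A dynamic reachability algorithm maintains a directed graph under the following operations:
\begin{enumerate}\itemsep -3pt
\item $\mathsf{insert}(p,q)$: add the edge $(p,q)$;
\item $\mathsf{delete}(p,q)$: remove the edge $(p,q)$;
\item $\mathsf{query}(u,v)$: report whether there is a directed path from $u$ to $v$.
\end{enumerate}
A \emph{fully dynamic} algorithm knows nothing about future operations, and an \emph{offline} algorithm knows all of them. Between the two lies the semi-online setting of Dobkin and Suri~\cite{DS91}, which we call the setting of \emph{announced deletions}. Operations arrive one at a time, and each insertion states the step at which its edge will be deleted, if ever. This covers offline sequences, insertion-only sequences and sliding windows.

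We study reachability in \emph{upward plane} digraphs. These are drawn without crossings so that every edge points upward, and they may have any number of sources and sinks. The main examples are subgraphs of the \emph{directed grid}, whose vertices are the cells $(i,j)\in[n]\times[m]$ and whose edges go from $(i,j)$ to $(i+1,j)$, $(i,j+1)$ and $(i+1,j+1)$.

The grid arises in curve matching. A \emph{traversal} is a path from $(1,1)$ to $(n,m)$ in the grid. For curves $a_1,\dots,a_n$ and $b_1,\dots,b_m$ in $\mathbb R^d$, the \emph{discrete Fr\'echet distance under translation} is
\[
\delta^*=\min_{t\in\mathbb R^d}\ \min_{\text{traversals }S}\ \max_{(i,j)\in S}\|a_i-b_j-t\|_2 .
\]
As $t$ moves, cells become usable or unusable. Searching for a good translation is therefore an offline dynamic reachability problem.

For $d=2$ and $m=n$, Jiang, Xu and Zhu~\cite{JXZ08} computed $\delta^*$ in $\widetilde O(n^6)$ time, where $\widetilde O$ hides polylogarithmic factors. Ben Avraham, Kaplan and Sharir~\cite{BKS15} obtained $\widetilde O(n^5)$ by handling each of $O(n^4)$ cell updates in $\widetilde O(n)$ time. Bringmann, K\"unnemann and Nusser~\cite{BKN21} processed $K$ offline cell updates in $O(n^2+Kn^{2/3}\log^2 n)$ time, which gives $\widetilde O(n^{14/3})$. They also proved that no $O(n^{4-\varepsilon})$ time algorithm exists under the Strong Exponential Time Hypothesis (SETH), and left the gap open. To our knowledge it has remained open, and no subpolynomial update time was known for the grid, even offline.

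We close the gap up to subpolynomial factors.

\begin{theorem}\label{thm:frechet}
For every fixed $d\ge2$, the discrete Fr\'echet distance under translation of two curves with $n$ and $m$ vertices in $\mathbb R^d$ can be computed deterministically in $O((nm)^d\log^{12}(nm))$ time. For $d=2$ and $m=n$ this is $\widetilde O(n^4)$.
\end{theorem}

The theorem follows from a general data structure.

\begin{theorem}\label{thm:dynamic}
Let $V\subseteq\{0,\dots,U-1\}^2$. There is a deterministic data structure that starts from the edgeless graph on $V$ and processes up to $T$ insertions, announced deletions and reachability queries in $O(\log^9(UT))$ worst case time each, provided that the straight-line drawing of the graph is upward plane at all times.
\end{theorem}

Our starting point is the fully dynamic $s$-$t$ edge connectivity algorithm of Jin and Sun~\cite{JS21}. Their key step makes the vertices touched by a batch of updates into terminals, and repairs the stored connectivity information at a cost that depends on the batch and hardly at all on the size of what is stored. Stacking batches of decreasing size then gives a worst case bound. We prove such a repair lemma for directed reachability. The drawing takes over the role that expander decomposition has in their work.

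Our repair only adds edges, which is why deletions must be announced. We do not obtain a fully dynamic algorithm, and we do not handle planar digraphs without an upward drawing. We have not optimized the logarithmic factors.

\subsection{Other related work}

\noindent\textbf{Dynamic planar reachability\ \ }
For planar digraphs with $N$ vertices, Subramanian~\cite{Sub93} gave a fully dynamic algorithm with $\widetilde O(N^{2/3})$ time per operation. Diks and Sankowski~\cite{DS07} obtained $\widetilde O(\sqrt N)$ for updates that respect an embedding. Karczmarz and W\l odarczyk~\cite{KW26} recently made further progress on planar digraphs, and gave the first sublinear bound for minor-free digraphs. These algorithms need no announcements and apply to more graphs than ours. Polylogarithmic bounds were known for planar $st$-graphs, which have one source and one sink~\cite{TP90}, and, amortized, for single-source reachability under deletions only~\cite{IKLS17}. For exact distances in dynamic planar graphs there are polynomial conditional lower bounds~\cite{AD16}.

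\medskip\noindent\textbf{Continuous Fr\'echet distance\ \ }
Buchin et al.~\cite{BBHNW25} decide the continuous problem under translation in the plane in $\widetilde O(n^{7+1/3})$ time. They reduce it to $O(n^6)$ offline updates of a grid with side length $O(n^2)$. Using Corollary~\ref{cor:grid} in their reduction gives $\widetilde O(n^6)$. We do not reprove that reduction, and nothing below depends on it.

\medskip\noindent\textbf{Techniques used in this paper\ \ }
The closest earlier work is~\cite{BKN21}. It describes the vertices reachable on a separator by an interval and a threshold, and combines this description with orthogonal range searching. We use both ideas. Short reachability labels for static planar digraphs are due to Thorup~\cite{Tho04}; his labels refer to separator paths that depend on the graph. Recursion over time with sparsifiers is standard for offline problems~\cite{Epp94,CDL21}. Our worst case schedule adapts the online-batch framework of~\cite{NSW17,JS21}, and related reductions for known deletion orders appear in~\cite{PR23}. The passage from deciding to optimizing uses parametric search~\cite{Meg83}, as in~\cite{BKS15}.

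\medskip\noindent\textbf{Organization\ \ }
Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:review} recalls the one consequence of planarity that we need. Section~\ref{sec:overview} states the repair lemma and outlines the approach. Section~\ref{sec:labels} defines the labels, and Section~\ref{sec:repair} repairs them. Sections~\ref{sec:dynamic} and~\ref{sec:frechet} prove Theorems~\ref{thm:dynamic} and~\ref{thm:frechet}.

\section{Notations}\label{sec:notation}

We assume that $U\ge2$ and $T\ge 2$ are powers of two, and write $\lambda=\log_2U$ and $W=4U^3$. The data structure runs on a word RAM with $O(\log(UT))$-bit words. The geometric part of Section~\ref{sec:frechet} uses the real RAM with square roots.

A vertex $v$ has coordinates $x(v)$ and $y(v)$, and $y(v)$ is its \emph{height}. An edge $(p,q)$ has tail $p$ and head $q$, and is drawn as a segment. A graph is \emph{upward plane} if $y(p)<y(q)$ for every edge $(p,q)$, no edge has a vertex in its interior, and two edges meet at most in a common endpoint. All paths are directed, and a single vertex is a path. We write $u\leadsto v$ if there is a path from $u$ to $v$. For a path $P$ and a real $h$ between the heights of its ends, $P(h)$ is the $x$-coordinate of $P$ at height $h$.

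\medskip\noindent\textbf{Slabs\ \ }
A \emph{dyadic interval} is a set of integers of the form $[k2^i,(k+1)2^i)$. A \emph{slab} is a dyadic interval $J\subseteq[0,U)$ with at least two elements. Its lower and upper halves are $J^-$ and $J^+$, and its \emph{midline} is the horizontal line at height $\max J^-+1/2$. We write $v\in J$ for $y(v)\in J$. Each vertex lies in $\lambda$ slabs. If $y(u)<y(v)$, then exactly one slab $J$ has $u\in J^-$ and $v\in J^+$.

\medskip\noindent\textbf{Positions\ \ }
An edge crosses a midline at a rational $x$-coordinate with denominator less than $2U$. Two different such numbers differ by more than $1/(4U^2)$. If a path or edge $P$ crosses the midline of $J$ at coordinate $x$, its \emph{position} is the integer $\pos_J(P)=\lfloor4U^2x\rfloor\in[0,W)$. Thus positions compare exactly as crossing points do. For an interval $\omega$ and a slab $J$ clear from context, $u\leadsto^{\omega}v$ means that some path from $u$ to $v$ has its position in $\omega$.

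For an integer $k\in[0,W)$, let
\[
\Down(k)=\{2^i\lfloor k/2^i\rfloor:0\le i\le\log_2W\},\qquad
\Up(k)=\{2^i\lceil k/2^i\rceil:0\le i\le\log_2W\}.
\]
The properties of these sets that we use are in Appendix~\ref{sec:appendix}.

\section{Review of Reachability Across a Line}\label{sec:review}

Two paths into the same vertex form a funnel. A path that enters the funnel and climbs high enough must touch one of its sides. This observation underlies the interval structure in~\cite{BKN21}, and we state it in the form we need.

\begin{lemma}\label{lem:funnel}
Let $J$ be a slab, $u\in J^-$ and $v\in J^+$. Let $P_1,Q,P_2$ be paths of an upward plane graph that cross the midline, with $\pos_J(P_1)\le\pos_J(Q)\le\pos_J(P_2)$. Suppose that one of the following holds.
\begin{enumerate}\itemsep -3pt
\item $P_1$ and $P_2$ end at $v$, and $Q$ starts at $u$ and ends at height at least $y(v)$.
\item $P_1$ and $P_2$ start at $u$, and $Q$ ends at $v$ and starts at height at most $y(u)$.
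\end{enumerate}
Then there is a path from $u$ to $v$ with position $\pos_J(Q)$.
\end{lemma}
\begin{proof}
Assume (1), and let $M$ be the height of the midline. If $Q(y(v))\le x(v)$, then $Q-P_1$ is nonnegative at $M$ and nonpositive at $y(v)$. Otherwise $Q-P_2$ is nonpositive at $M$ and positive at $y(v)$. By continuity, $Q$ meets some $P_i$ at a height in $[M,y(v)]$. The meeting point is a common vertex or lies on a common edge. Following $Q$ to this point and $P_i$ afterwards gives a path from $u$ to $v$ that agrees with $Q$ at height $M$. Case (2) is case (1) for the graph turned upside down with its edges reversed.
\end{proof}

\section{Overview of Our Technique}\label{sec:overview}

The structure of~\cite{BKN21} keeps information for every vertex on the boundary of a grid block. Its polynomial update time comes from revisiting these boundaries. We want the work for a batch to depend only on its \emph{terminals}, the endpoints of its edges. The following lemma achieves this and is our main technical result.

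\begin{lemma}\label{lem:main}
Every vertex $v$ of an upward plane graph $G$ has a label of $O(\lambda^2)$ words, determined by $G$ and $v$, with the following properties.
\begin{enumerate}\itemsep -3pt
\item If $G$ has no edges, the label of $v$ can be computed in $O(\lambda)$ time.
\item The labels of $u$ and $v$ decide $u\leadsto v$ in $O(\lambda)$ time.
\item Let $I$ be a set of new edges such that $G'=G\cup I$ is upward plane. Given only $I$ and the labels in $G$ of its terminals, one can build a \emph{repair structure} in $O(|I|\lambda^7)$ time. It converts the label in $G$ of any vertex into its label in $G'$ in $O(\lambda^7)$ time.
\end{enumerate}
\end{lemma}

A single insertion can change the labels of almost all vertices. We therefore never store all labels, and instead compute a label when it is needed.

\paragraph{Reachability labels}
Fix a slab and a vertex $u$ in its lower half. The positions of the paths from $u$ span an interval. By Lemma~\ref{lem:funnel}, $u$ reaches a vertex $v$ of the upper half if some path from $u$ crosses inside the span of $v$ and climbs to the height of $v$. We cannot store the best height for every subinterval. We store it for $O(\lambda)$ \emph{windows}, each running from an end of the span to a dyadic rounding of that end. The intersection of two spans is always a union of two windows, each belonging to one of the two vertices. This is enough to decide reachability.

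\paragraph{Label repair}
A new path from $u$ follows old edges to a terminal and then takes a new edge. So the new label of $u$ combines information from the terminals that $u$ reached before. Two properties make this efficient. First, the window values of a union of path families are determined by those of the families. Second, the old labels express reachability by three-dimensional dominance conditions, so range searching can combine the relevant terminals without listing them.

\paragraph{From batches to single operations}
Each repair in~\cite{JS21} lowers the connectivity parameter from $c^2+2c$ to $c$, and so only a few batches can be stacked. Our repair returns a label of exactly the same kind as it receives. We can thus stack $O(\log T)$ batches, one for each time scale, and their costs add. Announcements let us put long-lived edges into the early batches, so no edge ever has to be removed from a batch.

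\section{Warm-up: Existence of Short Reachability Labels}\label{sec:labels}

This section defines the labels and proves parts (1) and (2) of Lemma~\ref{lem:main}.

\begin{definition}[Summary]
Let $X$ be a finite nonempty set of (position, height) pairs. Let $\ell$ and $r$ be its smallest and largest positions. The \emph{span} of $X$ is $[\ell,r]$. Its \emph{left windows} are the intervals $[\ell,\mu]$ with $\mu\in\Up(\ell)$, and its \emph{right windows} are the intervals $[\mu,r]$ with $\mu\in\Down(r)$. The \emph{value} of a window is the largest height of a pair with position in the window. The \emph{summary} $\Sigma(X)$ consists of the span and the values of all windows. The empty set has an empty span and no windows.
\end{definition}

A summary takes $O(\lambda)$ words. A window may extend beyond the span, which does no harm.

\begin{definition}[Label]
Let $J$ be a slab and $P$ a path that crosses its midline.

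If $P$ starts in $J^-$ and ends at $w$, its \emph{forward pair} is $(\pos_J(P),\min\{y(w),\max J\})$. For $u\in J^-$, let $X_G(u,J)$ be the set of forward pairs of the paths of $G$ that start at $u$ and cross the midline, and let $\Sigma_G(u,J)=\Sigma(X_G(u,J))$.

If $P$ starts at $w$ and ends in $J^+$, its \emph{backward pair} is $(\pos_J(P),\max\{y(w),\min J\})$. For $v\in J^+$, let $\Sigma_G(v,J)$ be the summary of the backward pairs of the paths that end at $v$ and cross the midline, with \emph{smallest} heights as window values.

Let $\hi_G(v)$ be the largest height reachable from $v$, and $\lo_G(v)$ the smallest height of a vertex that reaches $v$. The \emph{label} of $v$ consists of its coordinates, $\hi_G(v)$, $\lo_G(v)$, and $\Sigma_G(v,J)$ for the $\lambda$ slabs $J$ containing $v$.
\end{definition}

When $G$ and $J$ are fixed, we speak of the span $\spn(v)$, the windows of $v$, and their values $\val(v,\omega)$.

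For the repair we need to decide more than reachability. We must also know whether a vertex is reached through a given window.

\begin{lemma}\label{lem:decode}
Let $u\in J^-$ and $v\in J^+$. Let $\omega$ be either $[0,W]$ or a window of $u$. Then $u\leadsto^\omega v$ if and only if at least one of the following holds.
\begin{enumerate}\itemsep -3pt
\item[(A)] Some window $\omega'$ of $u$ satisfies $\omega'\subseteq\omega\cap\spn(v)$ and $\val(u,\omega')\ge y(v)$.
\item[(B)] Some window $\omega'$ of $v$ satisfies $\omega'\subseteq\omega\cap\spn(u)$ and $\val(v,\omega')\le y(u)$.
\end{enumerate}
\end{lemma}

The proof uses the following covering property.

\begin{claim}\label{claim:cover}
In the setting of Lemma~\ref{lem:decode}, if $K=\omega\cap\spn(u)\cap\spn(v)$ is nonempty, then it is a union of at most two intervals, each a window of $u$ or of $v$.
\end{claim}
\begin{proof}
Write $\spn(u)\cap\spn(v)=[\alpha,\beta]$. One of the two spans starts at $\alpha$, and one ends at $\beta$.

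Suppose $\omega\supseteq[\alpha,\beta]$. By Fact~\ref{fact:dyadic}(2) there is $\mu\in\Up(\alpha)\cap\Down(\beta)$. Then $K=[\alpha,\mu]\cup[\mu,\beta]$ is the union of a left window and a right window.

Otherwise $\omega$ is a window of $u$. Suppose it is a right window $[\mu,r]$. Since $\beta\le r$, we must have $\alpha<\mu\le\beta$, and $K=[\mu,\beta]$. Fact~\ref{fact:dyadic}(1) gives $\mu\in\Down(\beta)$, so $K$ is a right window of a vertex whose span ends at $\beta$. Left windows are symmetric.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decode}]
Assume (A). Some path $Q$ from $u$ has its position in $\omega'$ and ends at height at least $y(v)$. The two ends of $\spn(v)$ are positions of paths into $v$, and $\pos_J(Q)$ lies between them. Lemma~\ref{lem:funnel}(1) gives a path from $u$ to $v$ with position $\pos_J(Q)\in\omega$. In the same way, (B) and Lemma~\ref{lem:funnel}(2) give $u\leadsto^\omega v$.

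Conversely, let $P$ be a path from $u$ to $v$ with position in $\omega$. This position lies in $K$. By Claim~\ref{claim:cover} it lies in a window $\omega'\subseteq K$ of $u$ or of $v$. In the first case $P$ shows $\val(u,\omega')\ge y(v)$, so (A) holds. In the second case $P$ shows $\val(v,\omega')\le y(u)$, so (B) holds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}(1) and (2)]
In the edgeless graph all summaries are empty, and $\hi(v)=\lo(v)=y(v)$. If $y(u)\ge y(v)$, then $u\leadsto v$ exactly when $u=v$. Otherwise take the slab with $u\in J^-$ and $v\in J^+$, and apply Lemma~\ref{lem:decode} with $\omega=[0,W]$. There are $O(\lambda)$ windows to check.
\end{proof}

\section{Incremental Label Update Algorithm}\label{sec:repair}

This section proves Lemma~\ref{lem:main}(3). Section~\ref{sec:merge} shows how to merge summaries. Section~\ref{sec:aggregate} shows how to combine values over the terminals reachable from a vertex. Section~\ref{sec:algorithm} puts the two together.

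\subsection{Summary Properties}\label{sec:merge}

\begin{lemma}\label{lem:merge}
$\Sigma(X_1\cup X_2)$ can be computed from $\Sigma(X_1)$ and $\Sigma(X_2)$ in $O(\lambda)$ time.
\end{lemma}
\begin{proof}
Assume both sets are nonempty. Let $r_1,r_2$ be their largest positions, and $r=\max\{r_1,r_2\}$. Consider a right window $[\mu,r]$ of the union. If $r_k<\mu$, then $X_k$ has no position in this window. Otherwise $\mu\le r_k\le r$, and Fact~\ref{fact:dyadic}(1) shows that $[\mu,r_k]$ is a right window of $X_k$. It contains the same pairs of $X_k$ as $[\mu,r]$ does. So the value of $[\mu,r]$ is the maximum of at most two stored values. Left windows are symmetric.
\end{proof}

We write $\Sigma(X_1)\vee\Sigma(X_2)=\Sigma(X_1\cup X_2)$. A \emph{join} is an associative, commutative and idempotent operation with a neutral element. We use two joins: $\vee$ on summaries, and maximum on heights with neutral element $-\infty$. Both take $O(\lambda)$ time.

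\subsection{Aggregation Procedure}\label{sec:aggregate}

\begin{lemma}\label{lem:aggregate}
Fix an upward plane graph $G$ and one of the two joins. There is a data structure, called an \emph{aggregator}, that stores entries $(v,s)$ consisting of a vertex and a value. It is initially empty. Given the label in $G$ of the vertex in the first argument, it supports:
\begin{enumerate}\itemsep -3pt
\item $\add(v,s)$: store the entry $(v,s)$, in $O(\lambda^6)$ time.
\item $\cross(u,J,\omega)$, where $u\in J^-$ and $\omega$ is $[0,W]$ or a window of $u$: return the join of the values of all entries $(v,s)$ with $v\in J^+$ and $u\leadsto^\omega v$ in $G$, in $O(\lambda^5)$ time.
\item $\reach(u)$: return the join of the values of all entries $(v,s)$ with $u\leadsto v$ in $G$, in $O(\lambda^6)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
For each slab $J$ we keep two orthant structures $\calD^A_J$ and $\calD^B_J$ from Fact~\ref{fact:orthant}, created on first use. We also keep a search tree that holds, for each vertex, the join of the values of its own entries.

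To add $(v,s)$, update the search tree. Then, for each slab $J$ with $v\in J^+$ and nonempty span $[\ell,r]$, insert the point $(\ell,r,y(v))$ into $\calD^A_J$. For each window $[\alpha,\beta]$ of $v$, insert the point $(\alpha,\beta,\val(v,[\alpha,\beta]))$ into $\calD^B_J$. All these points carry the value $s$. There are $O(\lambda^2)$ insertions, each taking $O(\lambda^4)$ time.

To answer $\cross(u,J,\omega)$, query $\calD^A_J$ with the orthant
\[
z_1\le\alpha,\quad z_2\ge\beta,\quad z_3\le\val(u,[\alpha,\beta])
\]
for each window $[\alpha,\beta]\subseteq\omega$ of $u$. If $\omega\cap\spn(u)$ is a nonempty interval $[\alpha,\beta]$, also query $\calD^B_J$ with the orthant
\[
z_1\ge\alpha,\quad z_2\le\beta,\quad z_3\le y(u).
\]
Return the join of the $O(\lambda)$ answers. An entry contributes to a query of the first kind exactly when it satisfies (A), and to the query of the second kind exactly when it satisfies (B). Repeated contributions do not matter, because the join is idempotent. So the answer is correct by Lemma~\ref{lem:decode}.

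To answer $\reach(u)$, join the values stored at $u$ itself with $\cross(u,J,[0,W])$ for all slabs $J$ with $u\in J^-$. Every vertex higher than $u$ lies in the upper half of one of these slabs.
\end{proof}

\subsection{Label Repair Algorithm}\label{sec:algorithm}

The \emph{forward label} of $u$ consists of $\hi(u)$ and the summaries for the slabs with $u\in J^-$. We show how to repair forward labels. The rest of the label is the forward label in the graph obtained by replacing $y$ with $U-1-y$ and reversing all edges. This map sends slabs to slabs and preserves positions, so a second copy of the structure repairs the rest.

Let $e=(p,q)\in I$, and let $J$ be a slab with $p\in J^-$. Let $Y(e,J)$ be the set of forward pairs of the paths of $G'$ that start with $e$ and cross the midline of $J$. If $q\in J^-$, these pairs are those of the paths from $q$. Otherwise $e$ itself crosses the midline, and all the pairs have the same position. Hence
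\begin{equation}\label{eq:edge}
\Sigma(Y(e,J))=
\begin{cases}
\Sigma_{G'}(q,J)&\text{if }q\in J^-,\\
\Sigma\big(\{(\pos_J(e),\min\{\hi_{G'}(q),\max J\})\}\big)&\text{otherwise.}
\end{cases}
\end{equation}

The repair structure consists of an aggregator $\calA$ for heights and an aggregator $\calA_J$ for summaries for each slab $J$, created on first use. All of them refer to the \emph{old} graph $G$. To \emph{record} the edge $e=(p,q)$ means to add $(p,\hi_{G'}(q))$ to $\calA$, and to add $(p,\Sigma(Y(e,J)))$ to $\calA_J$ for each slab $J$ with $p\in J^-$.

\begin{framed}
\noindent\textbf{Forward Label Algorithm}

\smallskip\noindent\textbf{Input:} The label of $u$ in $G$.

\noindent\textbf{Output:} The forward label of $u$ in $G'$.
\begin{enumerate}\itemsep -2pt
\item Output $\max\{\hi_G(u),\calA.\reach(u)\}$ as $\hi_{G'}(u)$.
\item For each slab $J$ with $u\in J^-$:
\begin{enumerate}
\item Let $\sigma$ be a copy of $\Sigma_G(u,J)$. For each of its windows $\omega$, replace the value by
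\[\max\big\{\val(u,\omega),\ \min\{\calA.\cross(u,J,\omega),\max J\}\big\}.\]
\item Output $\sigma\vee\calA_J.\reach(u)$ as $\Sigma_{G'}(u,J)$.
\end{enumerate}
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:forward}
Suppose the recorded edges form a subset of $I$ that includes every edge of $I$ whose tail has height at least $y(u)$. Then the Forward Label Algorithm is correct for $u$. It takes $O(\lambda^7)$ time.
\end{lemma}
\begin{proof}
Every edge of $I$ on a path from $u$ has been recorded. A path of $G'$ from $u$ either lies in $G$, or consists of a path of $G$ from $u$ to some $p$, an edge $(p,q)\in I$, and a path of $G'$ from $q$. Conversely, every such concatenation is a path of $G'$. This proves that Step (1) is correct.

Fix $J$. Among the paths of $G'$ that start at $u$ and cross the midline, consider those that use an edge of $I$. Let $X^-$ be the set of forward pairs of those whose first edge from $I$ has its tail in $J^-$. Define $X^+$ in the same way for $J^+$. If that tail lies above $J$, then the prefix before the edge is a path of $G$ with the same forward pair, since heights are capped at $\max J$. Therefore
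\[
X_{G'}(u,J)=X_G(u,J)\cup X^+\cup X^-.
\]

A path that contributes to $X^+$ crosses the midline within its prefix in $G$. So every position of $X^+$ already occurs in $X_G(u,J)$, and $X_G(u,J)\cup X^+$ has the same span and windows as $X_G(u,J)$. For such a window $\omega$, the largest height of a pair of $X^+$ with position in $\omega$ is the maximum of $\min\{\hi_{G'}(q),\max J\}$ over all $(p,q)\in I$ with $p\in J^+$ and $u\leadsto^\omega p$ in $G$. This equals $\min\{\calA.\cross(u,J,\omega),\max J\}$. Hence Step (2a) produces $\sigma=\Sigma(X_G(u,J)\cup X^+)$.

A path that contributes to $X^-$ has the same forward pair as its suffix starting with the first edge from $I$. So $X^-$ is the union of the sets $Y(e,J)$ over all $e=(p,q)\in I$ with $p\in J^-$ and $u\leadsto p$ in $G$. Hence $\calA_J.\reach(u)=\Sigma(X^-)$, and Step (2b) is correct by Lemma~\ref{lem:merge}.

The algorithm makes $O(\lambda)$ calls to $\reach$ and $O(\lambda^2)$ calls to $\cross$. Lemma~\ref{lem:aggregate} gives the running time.
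\end{proof}

Recording an edge needs the new forward label of its head. That label depends only on higher edges, so we record the edges from top to bottom.

\begin{framed}
\noindent\textbf{Repair Structure Construction Algorithm}

\smallskip\noindent\textbf{Input:} The set $I$, and the labels in $G$ of its terminals.

\noindent\textbf{Output:} The aggregators $\calA$ and $\calA_J$.

\smallskip\noindent For each $e=(p,q)\in I$, in order of nonincreasing $y(p)$:
\begin{enumerate}\itemsep -2pt
\item Run the Forward Label Algorithm on $q$.
\item Record $e$, using the result of Step (1) and Equation~\eqref{eq:edge}.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Lemma~\ref{lem:main}(3)]
Since $y(q)>y(p)$, all edges whose tails have height at least $y(q)$ are processed before $e$. By induction and Lemma~\ref{lem:forward}, Step (1) is correct and $e$ is recorded with the right values. At the end every edge is recorded, so Lemma~\ref{lem:forward} applies to every vertex.

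Each edge costs one run of the Forward Label Algorithm and $O(\lambda)$ calls to $\add$, for a total of $O(\lambda^7)$. Sorting costs $O(\lambda)$ per edge, because $|I|\le U^4$. The reflected copy has the same cost.
\end{proof}

\section{Dynamic Algorithm for Upward Plane Reachability}\label{sec:dynamic}

We now prove Theorem~\ref{thm:dynamic}. Number the operations $0,\dots,T-1$, and regard every insertion as creating a distinct edge. An edge $e$ is inserted at step $\ins(e)$ and deleted at step $\del(e)$, where $\del(e)=T$ if it is never deleted. Both numbers are known from step $\ins(e)$ on. We keep the edges in two search trees, keyed by these numbers.

\subsection{Multi-Level Structure}

A \emph{block} is a dyadic interval $B=[s,s+L)\subseteq[0,T)$. Its parent $\widehat B=[\hat s,\hat s+2L)$ is the block of twice the length that contains it. Let
\[
G_B=\{e:\ \ins(e)<s-2L\ \text{ and }\ \del(e)\ge s+L\},\qquad I_B=G_B\setminus G_{\widehat B}.
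\]
If $s\le2L$, then $G_B$ is empty. We call such a block \emph{trivial}. The root block $[0,T)$ is trivial.

\begin{claim}\label{claim:blocks}
For every nontrivial block $B=[s,s+L)$, the graph $G_B$ is upward plane, $G_{\widehat B}\subseteq G_B$, and $|I_B|\le4L$. From step $s-2L$ on, $I_B$ can be listed in $O(L\log T)$ time.
\end{claim}
\begin{proof}
All edges of $G_B$ are present after step $s-2L-1$, so $G_B$ is upward plane. The inclusion follows from $\hat s-4L\le s-2L$ and $\hat s+2L\ge s+L$. An edge of $I_B$ has $\ins(e)\in[\hat s-4L,s-2L)$ or $\del(e)\in[s+L,\hat s+2L)$. These ranges have at most $3L$ and $L$ steps, and each step inserts or deletes at most one edge. Every edge of $I_B$ is inserted before step $s-2L$. So we can look up the steps of the two ranges and keep the edges that qualify.
\end{proof}

For each nontrivial block $B$ we build the repair structure that converts labels in $G_{\widehat B}$ into labels in $G_B$. Suppose this has been done for $B$ and its nontrivial ancestors. Then we can compute the label of any vertex in $G_B$: start from its label in the edgeless graph, and apply the repair structures from the top down. This takes $O(\log^8(UT))$ time.

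\subsection{Update and Query Algorithm}

\begin{framed}
\noindent\textbf{Dynamic Reachability Algorithm}
\begin{enumerate}\itemsep -2pt
\item For each nontrivial block $B=[s,s+L)$, spread the following work evenly over the steps in $[s-2L,s-L)$: list $I_B$, compute the labels of its terminals in $G_{\widehat B}$, and build the repair structure of $B$.
\item To answer $\mathsf{query}(u,v)$ at step $t$, let $B=[t,t+1)$. Let $I$ be the set of edges inserted at step $t-2$ or $t-1$ that are still present. Build a repair structure from $G_B$ to $G_B\cup I$. Compute the labels of $u$ and $v$ in $G_B\cup I$, and decode them.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
The work for a nontrivial parent $\widehat B$ is finished before step $\hat s-2L\le s-2L$. So when the work for $B$ starts, the structures of all its nontrivial ancestors are ready. By Claim~\ref{claim:blocks} and Lemma~\ref{lem:main}, the work for $B$ is well defined and takes $O(L\log^8(UT))$ time. This is $O(\log^8(UT))$ per step. Different blocks of the same length are built during disjoint ranges of steps, so $O(\log T)$ blocks are under construction at any step. The total is $O(\log^9(UT))$ per step.

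At a query step $t$, the structures of $B=[t,t+1)$ and its ancestors are ready wherever these blocks are nontrivial. The graph $G_B$ consists of the present edges that were inserted before step $t-2$. Thus $G_B\cup I$ is the current graph, and $|I|\le2$. The query computes $O(1)$ labels, and its answer is correct by Lemma~\ref{lem:main}(2).
\end{proof}

In the grid problem of~\cite{BKN21}, updates switch cells on and off. A query asks whether some traversal uses only cells that are on.

\begin{corollary}\label{cor:grid}
Given an initial state of the $n\times m$ directed grid, an offline sequence of $K$ cell updates and queries can be processed in $O((nm+K)\log^9(nm+K))$ time.
\end{corollary}
\begin{proof}
Draw the cell $(i,j)$ at the point $(i-j+m,\ i+j)$. The resulting drawing of the grid is upward plane. Keep an edge exactly when both of its ends are on. The initial state takes $O(nm)$ insertions, and each cell update changes at most six edges. Since the sequence is known, so are all deletion times. A traversal exists exactly when $(1,1)$ is on and $(1,1)\leadsto(n,m)$. Apply Theorem~\ref{thm:dynamic}.
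\end{proof}

\section{Algorithm for Fr\'echet Distance Under Translation}\label{sec:frechet}

This section proves Theorem~\ref{thm:frechet}. The reduction follows the approach of~\cite{BKS15,BKN21}. We give a full proof that covers every fixed dimension and degenerate inputs.

Let $N=nm\ge2$, and call $c_{ij}=a_i-b_j$ the \emph{center} of cell $(i,j)$. For a given $\delta\ge0$, a cell is \emph{free at} $t$ if its center is within distance $\delta$ of $t$. We call $\delta$ \emph{feasible} if all cells of some traversal are free at some $t$. The number $\delta^*$ is the smallest radius of a ball enclosing the centers of a traversal. So $\delta$ is feasible if and only if $\delta\ge\delta^*$.

\subsection{Decision Algorithm}

\begin{lemma}\label{lem:decision}
Feasibility of a given $\delta\ge0$ can be decided in $O(N^d\log^9N)$ time.
\end{lemma}

We first restrict $t$ to $O(N^{d-1})$ circles. Let $F$ be a nonempty affinely independent set of at most $d-1$ centers. Let $o$ be its circumcenter in the affine hull $\aff F$, and let $R$ be its circumradius. Let $S_F$ be the set of points at distance exactly $\delta$ from every point of $F$. It is empty if $\delta<R$. Otherwise it is the sphere of radius $\rho=\sqrt{\delta^2-R^2}$ around $o$ in the flat through $o$ orthogonal to $\aff F$. That flat has dimension $d-|F|+1\ge2$.

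Fix orthonormal directions $e_1,e_2$ of the flat, independently of $\delta$. For $\delta\ge R$, let
\[
\Gamma_F=\{o+z_1e_1+z_2e_2:\ z_1^2+z_2^2=\rho^2\}\subseteq S_F .
\]

\begin{claim}\label{claim:circle}
If $\delta$ is feasible, then some traversal is free at a point of some $\Gamma_F$.
\end{claim}
\begin{proof}
Take a traversal for which the set $K$ of points where it is free is nonempty. This set is an intersection of closed balls of radius $\delta$ around centers. A boundary point of $K$ lies in $S_{\{c\}}$ for some center $c$. So we may choose $F$ of maximum size such that $S_F$ meets $K$.

If $|F|=d-1$, then $\Gamma_F=S_F$ and we are done. We are also done if $S_F\subseteq K$. Suppose neither holds. Since $S_F$ is connected, some $t\in S_F\cap K$ is the limit of a sequence of points in $S_F\setminus K$. One of the balls defining $K$, with center $c$, misses infinitely many of these points. Then $\|t-c\|=\delta$, and the distance to $c$ is not constant on $S_F$. The latter implies $c\notin\aff F$. So $F\cup\{c\}$ contradicts the choice of $F$.
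\end{proof}

On $\Gamma_F$, a cell with center $c$ is free exactly when
\begin{equation}\label{eq:halfplane}
\|o-c\|^2-R^2+2\langle o-c,\ z_1e_1+z_2e_2\rangle\le0 .
\end{equation}
In the $(z_1,z_2)$-plane this inequality defines a closed halfplane, the whole plane or the empty set. It does not depend on $\delta$. Write $(z_1,z_2)=\rho(\cos\theta,\sin\theta)$. The angles $\theta\in[0,2\pi]$ at which the cell is free form at most two disjoint closed intervals. We compare angles through the coordinates of the corresponding points.

\begin{proof}[Proof of Lemma~\ref{lem:decision}]
For each $F$ with $R\le\delta$, sort the $O(N)$ interval endpoints and start with all cells off. At each distinct endpoint $\theta$, switch on the cells with an interval starting at $\theta$, make a query, and then switch off the cells with an interval ending at $\theta$. Each query sees exactly the cells that are free at its angle.

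If a traversal is free at some angle, consider the intervals of its cells that contain this angle. The traversal is also free at the largest left endpoint of these intervals, where a query is made. By Claim~\ref{claim:circle}, some query therefore succeeds if and only if $\delta$ is feasible. Each of the $O(N^{d-1})$ sweeps is an offline sequence of $O(N)$ operations. Corollary~\ref{cor:grid} gives the running time.
\end{proof}

\subsection{Optimization Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:frechet}]
If $0$ is feasible, return $0$. Otherwise we maintain an infeasible $\delta_1$ and a feasible $\delta_2$, starting from $0$ and $\max_{i,j}\|c_{ij}\|$. To \emph{resolve} a list of $O(N^d)$ values, sort it and run binary search with Lemma~\ref{lem:decision}, until no listed value lies in the open interval $(\delta_1,\delta_2)$. This takes $O(N^d\log^{10}N)$ time.

For each $F$, consider the boundary lines of the halfplanes~\eqref{eq:halfplane}. First resolve, for all $F$ together, the value $R$ and the values of $\delta$ at which $\Gamma_F$ is tangent to one of these lines or passes through an isolated intersection of a line with the positive $z_1$-axis. Afterwards, as $\delta$ ranges over $(\delta_1,\delta_2)$, the same circles exist and every cell has the same number of intervals. Each endpoint is either constantly $0$ or $2\pi$, or moves continuously inside $(0,2\pi)$ along a fixed line.

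Endpoints on two different lines can coincide only when $\Gamma_F$ passes through the intersection of the lines. This happens for at most one value of $\delta$. Endpoints on the same line coincide always or never. So the outcome of comparing two endpoints, including equality, is constant on $(\delta_1,\delta_2)$ once at most one further value has been resolved.

Now sort the endpoints of all circles in parallel with Batcher's network~\cite{Bat68}, which has depth $O(\log^2N)$. In each round, resolve the $O(N^d)$ values arising from its comparisons, and then evaluate the comparisons at $(\delta_1+\delta_2)/2$. Use one last round to compare neighbors in the sorted orders.

At the end, every sweep has the same order of endpoints and the same ties for all $\delta\in(\delta_1,\delta_2)$. So the decision algorithm gives the same answer throughout this interval. Hence $\delta^*$ is not in its interior. Since $\delta_1<\delta^*\le\delta_2$, we return $\delta^*=\delta_2$. There are $O(\log^2N)$ rounds, for a total of $O(N^d\log^{12}N)$ time.
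\end{proof}

\begin{thebibliography}{BBHNW25}\small\itemsep -1pt

\bibitem[AD16]{AD16} A. Abboud and S. Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms. \emph{FOCS}, 2016.

\bibitem[Bat68]{Bat68} K. E. Batcher. Sorting networks and their applications. \emph{AFIPS Spring Joint Computer Conference}, 1968.

\bibitem[BBHNW25]{BBHNW25} K. Buchin, M. Buchin, Z. Huang, A. Nusser and S. Wong. Faster Fr\'echet distance under transformations. \emph{ICALP}, 2025.

\bibitem[BKN21]{BKN21} K. Bringmann, M. K\"unnemann and A. Nusser. Discrete Fr\'echet distance under translation: conditional hardness and an improved algorithm. \emph{ACM Transactions on Algorithms}, 2021. Preliminary version in \emph{SODA}, 2019.

\bibitem[BKS15]{BKS15} R. Ben Avraham, H. Kaplan and M. Sharir. A faster algorithm for the discrete Fr\'echet distance under translation. arXiv:1501.03724, 2015.

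\bibitem[CDK+21]{CDL21} P. Chalermsook, S. Das, Y. Kook, B. Laekhanukit, Y. P. Liu, R. Peng, M. Sellke and D. Vaz. Vertex sparsification for edge connectivity. \emph{SODA}, 2021.

\bibitem[DS91]{DS91} D. Dobkin and S. Suri. Maintenance of geometric extrema. \emph{Journal of the ACM}, 1991.

\bibitem[DS07]{DS07} K. Diks and P. Sankowski. Dynamic plane transitive closure. \emph{ESA}, 2007.

\bibitem[Epp94]{Epp94} D. Eppstein. Offline algorithms for dynamic minimum spanning tree problems. \emph{Journal of Algorithms}, 1994.

\bibitem[IK\L S17]{IKLS17} G. F. Italiano, A. Karczmarz, J. \L\k{a}cki and P. Sankowski. Decremental single-source reachability in planar digraphs. \emph{STOC}, 2017.

\bibitem[JS21]{JS21} W. Jin and X. Sun. Fully dynamic $s$-$t$ edge connectivity in subpolynomial time. \emph{FOCS}, 2021. arXiv:2004.07650.

\bibitem[JXZ08]{JXZ08} M. Jiang, Y. Xu and B. Zhu. Protein structure-structure alignment with discrete Fr\'echet distance. \emph{Journal of Bioinformatics and Computational Biology}, 2008.

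\bibitem[KW26]{KW26} A. Karczmarz and M. W\l odarczyk. Breaking two barriers for dynamic planar reachability. arXiv:2610.13473, 2026.

\bibitem[Meg83]{Meg83} N. Megiddo. Applying parallel computation algorithms in the design of serial algorithms. \emph{Journal of the ACM}, 1983.

\bibitem[NSW17]{NSW17} D. Nanongkai, T. Saranurak and C. Wulff-Nilsen. Dynamic minimum spanning forest with subpolynomial worst-case update time. \emph{FOCS}, 2017.

\bibitem[PR23]{PR23} B. Peng and A. Rubinstein. Fully-dynamic-to-incremental reductions with known deletion order (e.g.\ sliding window). \emph{SOSA}, 2023.

\bibitem[Sub93]{Sub93} S. Subramanian. A fully dynamic data structure for reachability in planar digraphs. \emph{ESA}, 1993.

\bibitem[Tho04]{Tho04} M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{Journal of the ACM}, 2004.

\bibitem[TP90]{TP90} R. Tamassia and F. P. Preparata. Dynamic maintenance of planar digraphs, with applications. \emph{Algorithmica}, 1990.

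\end{thebibliography}

\appendix
\section{Useful Properties of Dyadic Intervals}\label{sec:appendix}

Both facts below are standard. We include their proofs.

\begin{fact}\label{fact:dyadic}
The following hold for integers in $[0,W)$.
\begin{enumerate}\itemsep -3pt
\item If $\mu\in\Down(r)$ and $\mu\le r'\le r$, then $\mu\in\Down(r')$. If $\mu\in\Up(\ell)$ and $\ell\le\ell'\le\mu$, then $\mu\in\Up(\ell')$; here $\mu=W$ is allowed.
\item If $\alpha\le\beta$, then $\Up(\alpha)\cap\Down(\beta)$ contains an element of $[\alpha,\beta]$.
\end{enumerate}
\end{fact}
\begin{proof}
For (1), let $\mu=2^i\lfloor r/2^i\rfloor$. Then $\mu\le r'\le r<\mu+2^i$, so $\mu=2^i\lfloor r'/2^i\rfloor$. The statement for $\Up$ is symmetric.

For (2), take the largest $i\le\log_2W$ such that $[\alpha,\beta]$ contains a multiple $\mu$ of $2^i$. This multiple is unique. For $i=\log_2W$ this follows from $\beta<W$. For smaller $i$, one of two consecutive multiples would be divisible by $2^{i+1}$. Hence $\mu=2^i\lceil\alpha/2^i\rceil=2^i\lfloor\beta/2^i\rfloor$.
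\end{proof}

\begin{fact}\label{fact:orthant}
Fix a join that takes $O(\lambda)$ time on values of $O(\lambda)$ words. One can maintain a multiset of points of $\{0,\dots,W\}^3$, each with a value, under insertions and under queries for the join of the values in an orthant. Each operation takes $O(\lambda^4)$ worst case time, and the empty structure is created in constant time.
\end{fact}
\begin{proof}
A \emph{box} is a product of three dyadic intervals contained in $[0,2W)$. Keep a balanced search tree that stores the join of the values in each nonempty box. There are $U^{O(1)}$ boxes, so one access takes $O(\lambda)$ time. Each point lies in $O(\lambda^3)$ boxes, and each orthant, restricted to $[0,2W)^3$, is a union of $O(\lambda^3)$ boxes.
\end{proof}

\end{document}
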